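\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,d}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}

\title[Topology of isoperimetric hypersurfaces]{Morse index and topology of isoperimetric hypersurfaces in convex bodies}
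\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that, in high dimension, solutions of the isoperimetric problem in a convex body can have arbitrarily complicated topology. For every finite connected complex $K$ we construct a smooth strictly convex body and a volume for which every isoperimetric region has $K$ as a homotopy retract. In particular, there are smooth free boundary hypersurfaces of constant mean curvature and Morse index one, minimizing area for their volume, with arbitrarily large first Betti number. We also construct centrally symmetric bodies in which every least-area bisector is the product of a circle and a ball and is not a graph in any direction. This disproves the graph conjecture of Sternberg and Zumbrun and the dimension-free form of Jerison's two hyperplane conjecture. The proofs combine a propagation argument for the density $e^{-|x|}$ with a passage from densities to thin bodies. In $\R^3$ we find a strictly stable annulus in a strictly convex body, so Ros's disk conjecture cannot follow from stability. For minimizers in $\R^3$ that conjecture is not decided here.
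\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}
A hypersurface with few area-decreasing deformations is expected to be topologically simple, provided that the ambient space has nonnegative curvature and its boundary is convex. The most favorable case for this principle is the relative isoperimetric problem in a strictly convex body of Euclidean space. There the ambient metric is flat and the hypersurface minimizes area among all competitors enclosing the same volume. Its Morse index is one, the least possible value. We ask how much topology can remain in this case.

In dimension three, the index controls the topology through harmonic one-forms. The method is due to Ros \cite{Ros06} and was refined by Chodosh and Maximo \cite{CM23}. For a compact free boundary minimal surface of genus $g$ with $b$ boundary components in a mean-convex domain, it gives $3\Ind\ge 2g+b-1$; see Ambrozio, Carlotto, and Sharp \cite{ACS18} and Sargent \cite{Sargent17}. Versions for constant mean curvature appear in \cite{CO20,AH21}. Cavalcante, Mendes, and dos Santos \cite{CMS26} treated noncompact surfaces with compact boundary. Batista and Martins \cite{BM26}, whose paper is our starting point, treated noncompact boundary and left the optimality of such estimates open. The higher-dimensional estimates of \cite{ACS18} have constants that degenerate with the dimension. In closed manifolds of positive Ricci curvature, Caniato \cite{Caniato26} obtained a universal genus--index inequality in dimension three, whereas M\'aximo, Reiser, and Semola \cite{MRS} found index-one minimal hypersurfaces with unbounded first Betti number in higher dimensions. Their examples rely on the freedom to choose a curved ambient metric.

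For isoperimetric hypersurfaces in a convex body, much more than a bound has been expected. Sternberg and Zumbrun \cite{SZ99} proved that they are connected when the body is strictly convex, and conjectured that they are graphs; see also \cite{Jerison19}. In a strictly convex body of $\R^3$, Ros and Vergasta \cite{RV95} bounded the genus and the number of boundary components of a stable surface by three, and Ros \cite{Ros05} conjectured that isoperimetric surfaces are disks. Stable hypersurfaces in a round ball are disks in every dimension \cite{RV95,Nunes17,WX19}, and so are minimizers of sufficiently small volume in a fixed smooth body \cite{Fall10}. Jerison's two hyperplane conjecture \cite{Jerison19} predicts that a least-area bisector of a centrally symmetric convex body is trapped between two parallel hyperplanes. In its dimension-free form, each side of the bisector should contain a cap carrying a fixed fraction of the volume. Here a \emph{cap} is the intersection of the body with a half-space.

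Cylinders minimize in an infinite slab \cite{PR99}, but we know of no earlier bounded convex body with a noncontractible minimizer. Our first result shows that such bodies exist and that the topology can be as complicated as we wish. A \emph{smooth strictly convex body} is a bounded convex open set whose boundary is smooth and has positive principal curvatures. An \emph{isoperimetric region} $E\subset\Omega$ minimizes the area of $\Omega\cap\partial E$ for its volume. The closure $\Sigma$ of $\Omega\cap\partial E$ is its \emph{interface}.

\begin{theoremA}
Let $K$ be a finite connected simplicial complex. There is $v\in(0,1/2)$ such that, for every sufficiently large $d$, some smooth strictly convex body $\Omega\subset\R^d$ has the following property. If $E$ is any isoperimetric region of volume $v|\Omega|$, with interface $\Sigma$, then:
\begin{enumerate}
\item there are continuous maps $K\to E\to K$ whose composition is homotopic to the identity;
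\item for every $k\ge1$, the group $H^k(K;\Z)$ is a direct summand of the \v Cech cohomology group $\check H^k(\Sigma;\Z)$.
\end{enumerate}
If $K$ is a bouquet of circles, the body can be chosen so that all these interfaces are smooth up to the boundary.
\end{theoremA}

For example, every finitely presented group is a retract of the fundamental group of an isoperimetric region. Write $\Ind_s$ for the Morse index with respect to all variations and $\Ind_w$ for the index with respect to volume-preserving variations. The last assertion of Theorem~A rules out any dimension-free bound for the topology of constant mean curvature hypersurfaces in terms of the index.

\begin{corollary}\label{cor:index}
For every $k$, some smooth strictly convex body in Euclidean space contains a smooth, compact, embedded free boundary hypersurface $\Sigma$ of constant mean curvature with
\[
\Ind_w(\Sigma)=0,\qquad \Ind_s(\Sigma)=1,\qquad b_1(\Sigma)\ge k.
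\]
\end{corollary}

The volume fraction in Theorem~A is small. The next result concerns bisectors of symmetric bodies. We call $\Sigma$ a \emph{graph} if its orthogonal projection to some hyperplane is injective.

\begin{theoremB}
For every sufficiently large $m$, there is a centrally symmetric smooth strictly convex body $\Omega\subset\R^{2+m}$ such that the interface $\Sigma$ of every isoperimetric region of volume $|\Omega|/2$ has the following properties:
\begin{enumerate}
\item $\Sigma$ is smooth and diffeomorphic to $S^1\times\overline B{}^m$;
\item $\Sigma$ is not a graph;
\item one side of $\Sigma$ contains no cap of volume greater than $(3/4)^{m/2}|\Omega|$.
\end{enumerate}
\end{theoremB}

Thus the graph conjecture, the higher-dimensional analogue of the disk conjecture, and the dimension-free two hyperplane conjecture are all false. If minimality is weakened to stability, the first two conclusions already fail in dimension three.

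\begin{theoremC}
Some smooth strictly convex body in $\R^3$ contains an embedded free boundary annulus of constant mean curvature that is strictly stable under volume-preserving variations and is not a graph.
\end{theoremC}

A thin convex body over a base $D\subset\R^n$ behaves like $D$ with a density, and densities of this kind approximate $e^{-|x|}$ when the fibers have large dimension. This correspondence is classical; de Dios Pont \cite{deDios24} used a version of it to produce interior hot spots. The isoperimetric problem for radial densities such as $e^{-|x|}$ was studied by Kolesnikov and Zhdanov \cite{KZ11}, who described the planar solutions numerically. The argument of Section~\ref{sec:bisectors} uses the differential equation considered there.

The main difficulty in Theorem~A is to control all global minimizers in a domain with no symmetry. Our starting observation is that a convex domain close to a large ball can meet the sphere $\{|x|=R\}$ in any prescribed smooth region $Z$. We choose the volume of the part of the domain outside that sphere. A minimizer cannot enter far inside the sphere, because the density there is too large. On the other hand, once it contains one large ball, it contains every ball obtained by moving that ball along a path on which $|x|$ increases at a definite rate, and this rate may be as small as we wish. The minimizer is therefore forced to spread over $Z$.

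\textbf{The paper is organized as follows}. Section~\ref{sec:setting} collects the variational facts that we use. In Sections~\ref{sec:thin} and~\ref{sec:regularity}, we transfer information from the density $e^{-|x|}$ to thin convex bodies and prove regularity over bases of dimension at most three. Theorems~A, B, and~C are proved in Sections~\ref{sec:topology}, \ref{sec:bisectors}, and~\ref{sec:annulus}, respectively. Section~\ref{sec:scope} describes what the results leave open.

\section{Variational setting and a clearing-out lemma}\label{sec:setting}
Let $U\subset\R^d$ be bounded, open, and convex, and let $d\mu=\rho\dd x$ on $U$, where $\rho$ is continuous, positive, and log-concave on $\overline U$. For a set $F\subset U$ of finite perimeter, put
\[
P(F)=\int_{U\cap\partial^*F}\rho\dd\HH^{d-1},
\qquad
I(t)=\min\{P(F):\mu(F)=t\}.
\]
The minimum exists by compactness in $BV$. A minimizer $E$ is an \emph{isoperimetric region of fraction} $\mu(E)/\mu(U)$.

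Inclusions between sets of finite perimeter are understood up to null sets. We write $F^c=U\setminus F$, and $\overline F$ denotes the support of Lebesgue measure restricted to $F$. We say that $F$ \emph{avoids} a closed set $C$ if $\overline F\cap C=\varnothing$. In topological statements, a minimizer is represented by the open set $U\setminus\overline{E^c}$, and its interface is $\Sigma=\overline E\cap\overline{E^c}$.

We use the following published results.
\begin{enumerate}
\item[(P1)] The profile $I$ is concave on $[0,\mu(U)]$. See \cite{SZ99} for constant density and \cite[Theorem~1.8 and Section~6]{Milman09} for log-concave measures.
\item[(P2)] Suppose that $\partial U$ is smooth. Where $\rho$ is smooth, $\Sigma$ is a smooth hypersurface of constant weighted mean curvature meeting $\partial U$ orthogonally, outside a closed set of Hausdorff dimension at most $d-8$. The same holds, with zero mean curvature, for local minimizers of relative perimeter. See \cite{Gruter87,Morgan03,Maggi12}.
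\item[(P3)] Suppose that $\rho=1$, that the domains $U_j$ converge locally smoothly to $U_\infty$, and that $P(E_j)\le P(F)+\lambda_j|E_j\triangle F|$ for all $F\subset U_j$, where $\lambda_j\to0$. Then a subsequence converges locally in $L^1$ to a local minimizer of relative perimeter in $U_\infty$, and the interfaces converge locally in the Hausdorff sense. Near a regular point of the limit, including a boundary point, they are regular for large $j$ and converge as $C^1$ graphs. If they have constant mean curvature, this convergence is smooth. See \cite{GJ86,Maggi12,DPM15}.
\end{enumerate}

For $\rho=1$ and smooth $\Sigma$, the second variation is
\begin{equation}\label{eq:quadratic}
Q(u,u)=\int_\Sigma\bigl(|\nabla u|^2-|A|^2u^2\bigr)-\int_{\partial\Sigma}qu^2,
\qquad q=h^{\partial U}(N,N).
\end{equation}
Here $N$ and $A$ are the unit normal and the second fundamental form of $\Sigma$, and $h^{\partial U}\ge0$ is the second fundamental form of $\partial U$. The index of $Q$ is $\Ind_s$, and its index on functions of mean zero is $\Ind_w$. A smooth isoperimetric interface has $\Ind_w=0$, and hence $\Ind_s\le1$. If $U$ is strictly convex, $Q$ is negative definite on locally constant functions. In that case $\Sigma$ is connected and $\Ind_s=1$.

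Concavity of the profile allows us to remove the volume constraint.

\begin{lemma}\label{lem:chords}
Let $E$ be isoperimetric, with $0<t=\mu(E)\le\mu(U)/2$, and put
\[
\lambda=\frac{I(t)}t,\qquad \gamma=\frac{I(2t)-I(t)}t.
\]
Then, for $F\subset U$,
\begin{align}
P(F)&\ge P(E)-\lambda\,|\mu(F)-\mu(E)|,\label{eq:almost}\\
P(F)&\ge P(E)+\gamma\,\bigl(\mu(F)-\mu(E)\bigr)
\qquad\text{if }t\le\mu(F)\le2t.\label{eq:outward}
\end{align}
Inequality \eqref{eq:almost} also holds with $E^c$ in place of $E$.
\end{lemma}
\begin{proof}
We have $P(F)\ge I(\mu(F))$, and $I$ vanishes at $0$ and $\mu(U)$. By (P1), $I$ lies above its chords over $[0,t]$, $[t,\mu(U)]$, and $[t,2t]$. This gives both inequalities. The last assertion follows by taking complements.
\end{proof}

The next lemma is the usual density estimate, written so that it also applies to very thin domains; compare \cite{RVe15}.

\begin{lemma}\label{lem:clearing}
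Let $G$ be one of the sets $E,E^c$ of Lemma~\ref{lem:chords}, let $\phi$ be a $1$-Lipschitz function, and let $a,c>0$. Suppose that
\begin{equation}\label{eq:sobolev}
P(F)\ge c\,\mu(F)^{1-1/d}\qquad\text{for all }F\subset G\cap\{\phi<a\},
\end{equation}
and that
\[
\mu(G\cap\{\phi<a\})^{1/d}\le c\min\Bigl\{\frac1{2\lambda},\frac a{8d}\Bigr\}.
\]
Then $\mu(G\cap\{\phi<a/2\})=0$.
\end{lemma}
\begin{proof}
Put $G_s=G\cap\{\phi<s\}$ and $u(s)=\mu(G_s)$. For almost every $s<a$, the coarea formula gives $P(G_s)+P(G\setminus G_s)\le P(G)+2u'(s)$. By \eqref{eq:almost}, $P(G)\le P(G\setminus G_s)+\lambda u(s)$. Hence
\[
cu^{1-1/d}\le P(G_s)\le\lambda u+2u'\le\frac c2u^{1-1/d}+2u'.
\]
If $u(a/2)>0$, the nondecreasing function $u^{1/d}$ has derivative at least $c/(4d)$ almost everywhere on $(a/2,a)$. Then $u(a)^{1/d}>ca/(8d)$, contrary to the hypothesis.
\end{proof}

\section{From the exponential density to convex bodies}\label{sec:thin}
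Let $D=\{\beta<0\}\subset\R^n$ be bounded and nonempty, where $\beta$ is a smooth convex function on $\R^n$. In particular, $\nabla\beta\ne0$ on $\partial D$. Put
\[
g_m(x)=\frac2m\sqrt{m^{-2}+|x|^2},\qquad \rho_m=(1-g_m)^{m/2},
\]
where the integer $m\ge2$ is so large that $g_m\le1/2$ on $D$. The densities $\rho_m$ are log-concave and converge uniformly on $\overline D$ to $e^{-|x|}$. For small $\eps>0$, define
\begin{equation}\label{eq:body}
\Omega_{m,\eps}=\Bigl\{(x,w)\in\R^n\times\R^m:
\frac{|w|^2}{\eps^2}+g_m(x)+e^{\beta(x)/\eps}<1\Bigr\}.
\end{equation}
The defining function has positive definite Hessian, so $\Omega_{m,\eps}$ is a smooth strictly convex body. It is contained in $D\times\R^m$, and it is centrally symmetric if $\beta$ is even. It will always carry Lebesgue measure. A subset of $\Omega_{m,\eps}$ is said to avoid a compact set $C\subset\overline D$ if it avoids $C\times\R^m$.

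\begin{lemma}\label{lem:convergence}
Fix $v\in(0,1/2]$. Let $E_j$ be isoperimetric regions of fraction $v$ in one of the following settings:
\begin{enumerate}
\item[(a)] in $(D,\tilde\rho_j)$, where the continuous log-concave densities $\tilde\rho_j$ converge uniformly on $\overline D$ to a positive density $\rho$;
\item[(b)] in $\Omega_{m,\eps_j}$, where $m$ is fixed and $\eps_j\downarrow0$. In this case put $\rho=\rho_m$.
\end{enumerate}
After passing to a subsequence, there is an isoperimetric region $E$ of fraction $v$ in $(D,\rho)$ with the following property. If $E$ avoids a compact set $C\subset\overline D$, then $E_j$ avoids $C$ for large $j$; the same is true of $E^c$ and $E_j^c$. Moreover, the constants $\lambda$ associated with the $E_j$ in Lemma~\ref{lem:chords} are bounded.
\end{lemma}
\begin{proof}
Normalize all measures to have mass one. We prove (b); the proof of (a) is the same, without the variable $w$.

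Replacing $w$ by $w/\eps_j$ transforms $\Omega_{m,\eps_j}$ into convex sets $K_j$ that increase to
\[
K_\infty=\{(x,w):x\in D,\ |w|^2<1-g_m(x)\}.
\]
The volume of the fiber of $K_\infty$ over $x$ is proportional to $\rho_m(x)$. In these coordinates, the normalized perimeter is
\begin{equation}\label{eq:anisotropic}
P_j(F)=\frac1{|K_j|}\int_{K_j\cap\partial^*F}
\sqrt{|\nu_x|^2+\eps_j^{-2}|\nu_w|^2}\dd\HH^{n+m-1},
\end{equation}
where $\nu=(\nu_x,\nu_w)$ is the unit normal. Let $I_j$ be the corresponding profile and $I$ that of $(D,\rho_m)$.

If $F$ is a minimizer of fraction $v$ in $(D,\rho_m)$, then $(F\times\R^m)\cap K_j$ has fraction $v_j\to v$ and perimeter at most $(1+o(1))I(v)$. By concavity,
\[
I_j(v)\le I_j(v_j)\max\Bigl\{\frac v{v_j},\frac{1-v}{1-v_j}\Bigr\}\le(1+o(1))I(v).
\]
This bounds the constants $\lambda$. By \eqref{eq:anisotropic}, a subsequence of the $E_j$ converges in $L^1(K_\infty)$, and the $w$-derivatives of the characteristic function of the limit vanish. The fibers are convex, so the limit is $(E\times\R^m)\cap K_\infty$ for some $E\subset D$ of fraction $v$. Lower semicontinuity gives $P(E)\le I(v)$.

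The sets $K_j$ contain a fixed ball and are uniformly bounded. They therefore satisfy a relative isoperimetric inequality with a uniform constant. By \eqref{eq:anisotropic}, \eqref{eq:sobolev} holds in $\Omega_{m,\eps_j}$ for all sets of fraction at most $1/2$, with $d=n+m$ and $c$ independent of $j$. Suppose that $E$ avoids $C$, and put $\phi(x,w)=\dist(x,C)$. For some $a>0$, the fraction of $E_j\cap\{\phi<a\}$ tends to zero. Lemma~\ref{lem:clearing} shows that $E_j$ avoids $C$ for large $j$. The same argument applies to the complements.
\end{proof}

\begin{proposition}\label{prop:transfer}
Let $v\in(0,1/2]$, and let $C_+,C_-\subset\overline D$ be compact. Fix one of the following properties of a set $E$:
\begin{enumerate}
\item $E$ avoids $C_-$ and $E^c$ avoids $C_+$;
\item one of the sets $E,E^c$ avoids $C_-$.
\end{enumerate}
Suppose that every isoperimetric region of fraction $v$ in $(D,e^{-|x|})$ has this property. Then, for every sufficiently large $m$ and all $\eps<\eps_0(m)$, so does every isoperimetric region of fraction $v$ in $\Omega_{m,\eps}$.
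\end{proposition}
\begin{proof}
A sequence of counterexamples in $(D,\rho_{m_j})$, with $m_j\to\infty$, would contradict Lemma~\ref{lem:convergence}(a). Thus all minimizers of fraction $v$ in $(D,\rho_m)$ have the property when $m$ is large. For such an $m$, a sequence of counterexamples in $\Omega_{m,\eps_j}$, with $\eps_j\downarrow0$, would contradict Lemma~\ref{lem:convergence}(b).
\end{proof}

\section{Regularity over bases of low dimension}\label{sec:regularity}
The ambient dimension is large, so (P2) alone allows singularities. At the scale of the fibers, however, the interface has the area growth of an $(n-1)$-dimensional surface.

\begin{proposition}\label{prop:smooth}
Let $n\le3$, and fix $m$ and $v\in(0,1/2]$. For small $\eps$, the interface of every isoperimetric region of fraction $v$ in $\Omega_{m,\eps}$ is smooth up to the boundary.

Moreover, let $\Sigma_j$ be such interfaces for a sequence $\eps_j\downarrow0$, and let $(x_j,w_j)\in\Sigma_j$, with $x_j$ in a compact subset of $D$. Then a subsequence of $\eps_j^{-1}\bigl(\Sigma_j-(x_j,0)\bigr)$ converges locally smoothly, with multiplicity one, to a disjoint union of sets $\Pi\times\overline B$. Here $\Pi$ is an affine hyperplane of $\R^n$ and $B$ is a ball centered at the origin of $\R^m$.
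\end{proposition}
\begin{proof}
Take arbitrary points $(x_j,w_j)\in\Sigma_j$, and write $x=x_j+\eps_j\xi$, $w=\eps_j\zeta$. Along a subsequence, the rescaled bodies converge locally smoothly to a smooth convex domain
\[
\Omega_\infty=\{|\zeta|^2+g_\infty+\alpha e^{p\cdot\xi}<1\},
\qquad 0\le g_\infty\le\tfrac12,\quad 0\le\alpha\le1.
\]
Here $p=\lim\nabla\beta(x_j)$, which is nonzero if $\alpha>0$. By \eqref{eq:almost} and Lemma~\ref{lem:convergence}, the rescaled regions satisfy the hypothesis of (P3) with constants $O(\eps_j)$. Let $E_\infty$ be a locally minimizing limit, and let $\Sigma_\infty$ be its interface.

Comparison with $E_\infty\setminus\{|\xi|<s\}$ gives
\[
\HH^{n+m-1}(\Sigma_\infty\cap\{|\xi|<s\})\le Cs^{n-1}\le Cs^2
\qquad\text{for }s\ge1.
\]
The form \eqref{eq:quadratic} is nonnegative on functions with compact support in the regular part of $\Sigma_\infty$. By (P2), the singular set has zero capacity, so the same holds for all compactly supported Lipschitz functions. Logarithmic cutoffs in $|\xi|$ now give $A=0$ on the regular part and $q=0$ on its boundary.

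Each component of the regular part is thus an open and closed subset of a hyperplane section of $\overline\Omega_\infty$ from which the singular set has been removed. That set is too small to disconnect the section, so the closure of the component is the entire section. Two distinct such sections are disjoint. Indeed, both are orthogonal to $\partial\Omega_\infty$; if they met, they would meet in $\Omega_\infty$ along a singular set of dimension $n+m-2$. By the area bound the family of sections is locally finite, and hence $\Sigma_\infty$ is smooth.

By (P3), $(x_j,w_j)$ is a regular point for large $j$. Since the points were arbitrary, this proves the first assertion. If the $x_j$ stay in a compact subset of $D$, then $\alpha=0$ and $\Omega_\infty=\R^n\times B$. The condition $q=0$ says that the normal of each section has no $\zeta$-component. This proves the second assertion.
\end{proof}

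\section{Minimizers with prescribed topology}\label{sec:topology}
\subsection{The weighted domain}
Let $n\ge3$, and let $Z\subsetneq S^{n-1}$ be a compact connected domain with smooth boundary. Choose $f\in C^\infty(S^{n-1})$ with $Z=\{f\ge0\}$ and no critical values in $[-2,2]$. The sets $Z_a=\{f\ge a\}$, $|a|\le2$, are diffeomorphic to $Z$, and the inclusions between them are homotopy equivalences. Write $x=r\theta$, with $r=|x|$. Fix $\kappa>0$ so small that $\kappa|f|\le1/2$ and
\[
D_1=\{r\theta:0\le r<1+\kappa f(\theta)\}
\]
is a smooth strictly convex body. Put $D_R=RD_1$, with the measure $d\mu=e^{-r}dx$, and let
\[
t_R=\mu(D_R\cap\{r>R\}),
\]
\[
C_+=R(1+\kappa)Z_2\subset D_R,\qquad
C_-=\overline{D_R}\cap\{r\le R(1-\kappa)\}.
\]

\begin{proposition}\label{prop:model}
For large $R$, every isoperimetric region $E\subset D_R$ with $\mu(E)=t_R$ avoids $C_-$, and its complement avoids $C_+$.
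\end{proposition}

Until the end of the proof, $t=t_R$ and $E$ is such a minimizer. The symbol $o(1)$ refers to $R\to\infty$ and is uniform in $E$. Integration in polar coordinates gives
\begin{equation}\label{eq:volume}
t=(1+o(1))|Z|R^{n-1}e^{-R},\qquad
I(t)\le|Z|R^{n-1}e^{-R}=(1+o(1))t.
\end{equation}

We first show that this upper bound is asymptotically exact. Put $X=x/\sqrt{1+r^2}$. Regard $F\subset D_R$ as a set of finite perimeter in $\R^n$, with inner unit normal $\nu_F$, and define the nonnegative measure
\[
\sigma_F=(1-X\cdot\nu_F)\,\HH^{n-1}|_{\partial^*F}.
\]
It includes the part of $\partial^*F$ lying on $\partial D_R$.

\begin{lemma}\label{lem:calibration}
The constants of Lemma~\ref{lem:chords} satisfy $\lambda\le1+o(1)$ and $\gamma\ge1-o(1)$. Moreover,
\begin{equation}\label{eq:deficit}
\int_{\R^n}e^{-r}\dd\sigma_E=o(t).
\end{equation}
\end{lemma}
\begin{proof}
We have $\diver(e^{-r}X)=-e^{-r}\psi$, where $\psi=|X|-\diver X\ge1-C/(1+r)$. The convex set $D_R$ lies between $B_{R/2}$ and $B_{2R}$, so $X\cdot\nu_F\le-1/5$ on $\partial^*F\cap\partial D_R$. There $1-X\cdot\nu_F\le-10X\cdot\nu_F$. The divergence theorem gives
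\[
\int_F\psi\dd\mu=\int_{\partial^*F}e^{-r}X\cdot\nu_F\dd\HH^{n-1}
\le P(F)-\frac1{10}\int e^{-r}\dd\sigma_F.
\]
Fix $L>1$ and suppose that $\mu(F)\le2t$. For large $R$, the relative isoperimetric inequality in $B_L$ gives $\mu(F\cap B_L)\le C_Lt^{1/n}P(F)$. Therefore
\begin{equation}\label{eq:calibration}
\Bigl(1-\frac CL\Bigr)\mu(F)+\frac1{10}\int e^{-r}\dd\sigma_F
\le\bigl(1+C_Lt^{1/n}\bigr)P(F).
\end{equation}
Since $t\to0$ and $L$ is arbitrary, $I(2t)\ge(2-o(1))t$. Together with \eqref{eq:volume}, this gives the bounds for $\lambda$ and $\gamma$. Taking $F=E$ in \eqref{eq:calibration} gives \eqref{eq:deficit}.
\end{proof}

\begin{lemma}\label{lem:inner}
There is $\delta>0$ such that, for large $R$, for $G=E$ or $G=E^c$, and for every $p\in\R^n$,
\begin{equation}\label{eq:density}
|G\cap B_1(p)|\le\delta\quad\Longrightarrow\quad|G\cap B_{1/2}(p)|=0.
\end{equation}
In particular, $E\subset\{r\ge R-\sqrt R\}$ for large $R$.
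\end{lemma}
\begin{proof}
The unweighted relative isoperimetric inequality in $D_R$ has a constant independent of $R$, by scaling. The measure $e^{|p|}\mu$ has density between $e^{-1}$ and $e$ on $D_R\cap B_1(p)$, and multiplying $\mu$ by a constant does not change $\lambda$. Hence Lemma~\ref{lem:clearing}, applied to this measure with $\phi(x)=|x-p|$ and $a=1$, gives \eqref{eq:density}. If $|p|\le R-\sqrt R$, then $|E\cap B_1(p)|\le e^{|p|+1}t=o(1)$ by \eqref{eq:volume}.
\end{proof}

\subsection{Finding and moving a large ball}
\begin{lemma}\label{lem:seed}
There are radii $\ell=\ell(R)$, with $\ell\to\infty$ and $\ell=o(R)$, such that $E$ contains a ball $B_\ell(p_0)$ with
\[
\overline{B_\ell(p_0)}\subset D_R,\qquad \bigl||p_0|-R\bigr|\le2\sqrt R.
\]
\end{lemma}
\begin{proof}
It suffices to prove the assertion for each fixed $\ell\ge2$ and all large $R$. By \eqref{eq:volume}, $\mu(\{r>R+\sqrt R-1\})=o(t)$. Fubini's theorem and \eqref{eq:deficit} therefore give
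\[
\int_{|p|\le R+\sqrt R}\mu(E\cap B_1(p))\dd p\ge\frac{|B_1|}2\,t,
\qquad
\int_{\R^n}\int_{B_{20\ell}(p)}e^{-r}\dd\sigma_E\dd p=o(t).
\]
The weight varies by a bounded factor on $B_{20\ell}(p)$. We can thus choose $p$, with $|p|\le R+\sqrt R$, such that
\begin{equation}\label{eq:good-point}
|E\cap B_1(p)|>0,\qquad \sigma_E(B_{20\ell}(p))\le o(1)\,|E\cap B_1(p)|.
\end{equation}
By Lemma~\ref{lem:inner}, $|p|\ge R-\sqrt R-1$. Put $\theta=p/|p|$ and $p_0=p+10\ell\theta$. On $B_{20\ell}(p)$ we have $X=\theta+o(1)$.

Let $z\in B_{3\ell}(10\ell\theta)$. A unit vector $\nu$ with $z\cdot\nu<0$ satisfies $\theta\cdot\nu\le3/10$, and hence $X\cdot\nu\le1/2$ on $B_{20\ell}(p)$. On that ball, the negative part of the measure $z\cdot D\mathbf 1_E$ is therefore at most $2|z|\sigma_E$. Integration along segments parallel to $z$ gives
\[
\bigl|\{x\in E\cap B_1(p):x+z\notin E\}\bigr|\le26\ell\,\sigma_E(B_{20\ell}(p)).
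\]
Integrating in $z$, we obtain
\[
|E\cap B_1(p)|\,|B_{2\ell}(p_0)\setminus E|\le26\ell\,|B_{3\ell}|\,\sigma_E(B_{20\ell}(p)).
\]
By \eqref{eq:good-point}, $|B_{2\ell}(p_0)\setminus E|=o(1)$. Since $E$ is contained in the convex set $D_R$, this forces $B_{3\ell/2}(p_0)\subset D_R$. Finally, \eqref{eq:density} with $G=E^c$ gives $B_\ell(p_0)\subset E$.
\end{proof}

The following propagation lemma is the main step. It uses the volume of $E$ only through the bound $\gamma\ge1-o(1)$.

\begin{lemma}\label{lem:propagation}
Fix $s>0$, and let $\ell$ be as in Lemma~\ref{lem:seed}. The following holds for large $R$. Let $p'=p+\tau\omega$, where
\[
|p|\ge R/2,\qquad 0<\tau\le1,\qquad|\omega|=1,\qquad\omega\cdot p\ge s|p|.
\]
If $B_\ell(p)\subset E$ and $\overline{B_\ell(p')}\subset D_R$, then $B_\ell(p')\subset E$.
\end{lemma}
\begin{proof}
Put $B=B_\ell(p')$ and $G=B\setminus E\subset B\setminus B_\ell(p)$. Since $|p|\le|p'|$, the reflection exchanging $p$ and $p'$ maps $B\setminus B_\ell(p)$ into $B_\ell(p)$ without increasing $r$. Thus $\mu(G)\le\mu(B_\ell(p))\le t$. By \eqref{eq:outward} and submodularity of the perimeter,
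\begin{equation}\label{eq:submodular}
\gamma\mu(G)\le P(E\cup B)-P(E)\le P(B)-P(E\cap B).
\end{equation}
Let $Y$ be a smooth vector field with $|Y|\le1$ that equals $(x-p')/|x-p'|$ where $|x-p'|\ge\ell-1$, in particular on $G$. Then
\[
P(B)=\int_B\diver(e^{-r}Y)\dd x,\qquad
P(E\cap B)\ge\int_{E\cap B}\diver(e^{-r}Y)\dd x.
\]
With $\theta=x/|x|$, inequality \eqref{eq:submodular} yields
\begin{equation}\label{eq:crescent}
\gamma\mu(G)\le\int_G\Bigl(\frac{n-1}{\ell-1}-Y\cdot\theta\Bigr)\dd\mu.
\end{equation}

On $G$ we have $|x-p|>|x-p'|$, so $Y\cdot\omega\ge-1/(2\ell-2)$. Since $\ell=o(R)$, we also have $\theta\cdot\omega\ge s-o(1)$ there. Hence $|Y+\theta|\ge s-o(1)$, and
\[
-Y\cdot\theta=1-\tfrac12|Y+\theta|^2\le1-\tfrac12s^2+o(1).
\]
By Lemma~\ref{lem:calibration}, the integrand in \eqref{eq:crescent} is strictly less than $\gamma$ for large $R$. Therefore $\mu(G)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
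Lemma~\ref{lem:inner} shows that $E$ avoids $C_-$. Suppose that the other assertion fails along a sequence $R\to\infty$. Then there are minimizers $E$ and points $p_1\in C_+$ with $B_1(p_1)\not\subset E$. Let $p_0$ be given by Lemma~\ref{lem:seed}. Along a subsequence,
\[
p_0/R\longrightarrow\theta_0\in\overline{D_1}\cap S^{n-1}=Z,
\qquad
p_1/R\longrightarrow(1+\kappa)\theta_1,\quad\theta_1\in Z_2.
\]

Since $Z$ is connected and $\nabla f\ne0$ on $\partial Z$, there is a smooth path $\theta:[0,1]\to Z$ from $\theta_0$ to $\theta_1$ with $f(\theta(u))\ge cu$, for some $c\in(0,1)$. Follow the path $(1+\kappa cu/2)\theta(u)$ and then the radial segment to $(1+\kappa)\theta_1$. The resulting curve lies in $D_1$, except possibly for its initial point, and $r$ has positive derivative along it. A sufficiently fine inscribed polygon has all its vertices but the first in $D_1$. There is also $s>0$ such that the unit direction $\omega$ of each side satisfies $\omega\cdot x\ge2s|x|$ along that side.

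Dilate this polygon by $R$, and replace its endpoints by $p_0$ and $p_1$. For large $R$ we have $\omega\cdot x\ge s|x|$ and $|x|\ge R/2$ along every side. The closed balls of radius $\ell$ about the vertices lie in $D_R$: for the first vertex this is part of Lemma~\ref{lem:seed}, and for the others it follows from $\ell=o(R)$. By convexity, the same is true at every point of the polygon. Repeated application of Lemma~\ref{lem:propagation} gives $B_\ell(p_1)\subset E$, a contradiction.
\end{proof}

\subsection{Passage to the convex body}
\begin{proof}[Proof of Theorem~A and Corollary~\ref{cor:index}]
Embed $K$ in a sphere $S^{n-1}$ of sufficiently large dimension, and let $Z$ be a smooth regular neighborhood of its image. If $K$ is a bouquet of $k$ circles, take $n=3$ and let $Z$ be $S^2$ with $k+1$ disks removed. In both cases $Z$ is homotopy equivalent to $K$.

Fix $R$ so large that Proposition~\ref{prop:model} holds and $v=t_R/\mu(D_R)<1/2$. The domain $D=D_R$ has a smooth convex defining function: compose its gauge with a suitable smooth convex nondecreasing function that is constant near zero. By Proposition~\ref{prop:transfer}, for every large $m$ and small $\eps$, each minimizer $E$ of fraction $v$ in $\Omega=\Omega_{m,\eps}$ avoids $C_-$, and $E^c$ avoids $C_+$. For small $\eps$ we also have $C_+\times\{0\}\subset\Omega$. Hence
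\[
i:Z_2\longrightarrow E,\qquad i(\theta)=\bigl(R(1+\kappa)\theta,0\bigr),
\]
is well defined. If $(r\theta,w)\in\overline E$, then $R(1-\kappa)<r\le R(1+\kappa f(\theta))$. Thus
\[
j:\overline E\longrightarrow Z_{-1},\qquad j(x,w)=x/|x|,
\]
is also well defined. The composition $j\circ i$ is the inclusion $Z_2\subset Z_{-1}$, which is a homotopy equivalence. This proves (1), and shows that $H^k(K;\Z)$ is a direct summand of $\check H^k(\overline E;\Z)$.

The compact sets $\overline E$ and $\overline{E^c}$ cover the contractible set $\overline\Omega$, and their intersection is $\Sigma$. The Mayer--Vietoris sequence in \v Cech cohomology gives
\[
\check H^k(\Sigma;\Z)\cong\check H^k(\overline E;\Z)\oplus\check H^k(\overline{E^c};\Z),
\qquad k\ge1.
\]
This proves (2). For $n=3$, smoothness follows from Proposition~\ref{prop:smooth} after decreasing $\eps$. The corollary then follows from the discussion after \eqref{eq:quadratic}.
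\end{proof}

\section{Least-area bisectors of symmetric bodies}\label{sec:bisectors}
We now take $D=B_L\subset\R^2$, $\beta(x)=|x|^2-L^2$, and $v=1/2$.

\begin{lemma}\label{lem:closed}
If $L$ is large, there is $L'<L$ such that, for every isoperimetric region $E$ of fraction $1/2$ in $(B_L,e^{-|x|})$, one of the sets $E,E^c$ avoids $\{L'\le|x|\le L\}$.
\end{lemma}
\begin{proof}
In this proof, $o(1)$ refers to $L\to\infty$. The total measure is $2\pi+o(1)$. The radius of the centered bisecting circle tends to the solution $r_*$ of $(1+r_*)e^{-r_*}=1/2$. Since $e^{1.7}>5.4$, we have $r_*<1.7$, and
\[
2\pi r_*e^{-r_*}=\frac{\pi r_*}{1+r_*}<\frac{17\pi}{27}<1.98.
\]
For large $L$, it follows that
\begin{equation}\label{eq:circle}
P(E)<1.98,\qquad\lambda<2/3.
\end{equation}
Away from the origin, the interface consists of smooth curves orthogonal to $\partial B_L$. If $N$ is the outer normal of $E$ and $k=\diver N$ is the curvature, then $k-x\cdot N/r$ equals a constant $H$. By \eqref{eq:almost} and the first variation formula, $|H|\le\lambda$. Differentiation with respect to arclength gives $(x\cdot N)'=krr'$, and hence
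\begin{equation}\label{eq:first-integral}
(e^{-r}x\cdot N)'=Hre^{-r}r'.
\end{equation}

Suppose that the interface meets $\partial B_L$. Then it does so in at least two points, and $x\cdot N=0$ at each of them. If $H=0$, \eqref{eq:first-integral} shows that the curves issuing from these points are radii. Thus $P(E)\ge2(1-e^{-L})$, contradicting \eqref{eq:circle}.

If $H\ne0$, then along a curve issuing from $\partial B_L$ we have
\[
\frac{|x\cdot N|}r=c(r):=|H|\,\frac{e^r}r\int_r^Lse^{-s}\dd s
=|H|\int_0^{L-r}\Bigl(1+\frac ur\Bigr)e^{-u}\dd u.
\]
The function $c$ has negative derivative and tends to infinity as $r\to0$. In polar coordinates $(r,\vartheta)$, the curve satisfies $r'^2=1-c^2$ and $r|\vartheta'|=c$. It therefore descends to the radius $r_0$ at which $c=1$. By uniqueness for its differential equation, it is symmetric about the line joining that point to the origin, and so returns to $\partial B_L$. From $c(r)\le|H|(1+1/r)$ and $|H|\le2/3$, we obtain $r_0\le3|H|\le2$.

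Each half of the curve turns about the origin through an angle at most $\pi$, since otherwise it would meet its mirror image. For $r\le L-1$ we have $c\ge|H|/2$. Consequently,
\[
\pi\ge\int_{r_0}^L\frac{c(r)}r\dd r\ge\frac{|H|}2\log\frac{L-1}2.
\]
Thus $H=o(1)$ and $r_0=o(1)$. But then $P(E)\ge2(e^{-r_0}-e^{-L})=2-o(1)$, again contradicting \eqref{eq:circle}.

Fix a large $L$. We have proved that, for each minimizer, either $E$ or $E^c$ avoids $\partial B_L$, and hence a closed collar of it. Lemma~\ref{lem:convergence}(a), applied to a constant sequence of densities, shows that the width of this collar can be chosen independently of $E$.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Fix $L$ and $L'$ as above. By Proposition~\ref{prop:transfer}, for large $m$ and small $\eps$, one side of every least-area bisector $\Sigma$ of $\Omega=\Omega_{m,\eps}$ has its closure in $\{|x|<L'\}$. Call that side $E$. By Proposition~\ref{prop:smooth}, $\Sigma$ is smooth for small $\eps$, and hence connected. We shall decrease $\eps$ a few more times, always uniformly in $\Sigma$.

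\emph{Topology.}
The fiber of $\Omega$ over $x$ is a ball of radius $\eps h_\eps(x)$, where $h_\eps\to\sqrt{1-g_m}$ smoothly on $\{|x|\le L'\}$. Consider
\[
\Psi:\Sigma\longrightarrow\overline B{}^m,\qquad
\Psi(x,w)=\frac w{\eps h_\eps(x)}.
\]
The preimage of $S^{m-1}$ is $\partial\Sigma$. The second assertion of Proposition~\ref{prop:smooth} shows that, for small $\eps$, both $\Psi$ and its restriction $\partial\Sigma\to S^{m-1}$ are submersions. By Ehresmann's theorem, $\Sigma$ is diffeomorphic to $\Gamma\times\overline B{}^m$, where $\Gamma=\Sigma\cap\{w=0\}$ is a closed one-manifold. Since $\Sigma$ is connected, $\Gamma$ is a circle. This proves (1).

\emph{Rotational symmetry.}
We claim that $\Sigma$ is invariant under $SO(m)$ for small $\eps$. Let $u$ be the normal component of a rotation field of $\R^m$. Rotations preserve $\Omega$, so
\[
\Delta u+|A|^2u=0\quad\text{on }\Sigma,\qquad
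\partial_\eta u=qu\quad\text{on }\partial\Sigma,
\]
where $\eta$ is the outer conormal. Also $u=0$ on $\Gamma$. Suppose that $u\not\equiv0$ along a sequence $\eps_j\downarrow0$. Normalize so that $\max|u|=\max u=1$, and rescale as in Proposition~\ref{prop:smooth} at a maximum point. Elliptic estimates give a limit that is harmonic on $\R\times\overline B$, satisfies the Neumann condition, and attains its maximum value one. It is constant by the strong maximum principle and Hopf's lemma. This is impossible, since it vanishes on $\R\times\{0\}$.

\emph{Projections.}
Let $e=(a,c)\in\R^2\times\R^m$ be nonzero. If $a=0$, the line $\{(x,\tau c)\}$ through a point of $\Psi^{-1}(c/|c|)$ meets $\Sigma$ at least twice, by symmetry. If $a\ne0$, note that along $\Gamma$ the normal $N$ is the normal of this closed planar curve, again by symmetry. Thus $N\cdot e$ changes sign. Up to a constant factor, $N\cdot e$ is the Jacobian of the projection along $e$. An injective smooth map from a connected oriented manifold to a Euclidean space of the same dimension cannot have a Jacobian that changes sign. This proves (2).

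\emph{Caps.}
Suppose that a nonempty cap $C=\Omega\cap\{a\cdot x+c\cdot w>\tau\}$ is contained in $E$. Since $g_m\le1/2$, for small $\eps$ all points with $|x|=L'$ and $|w|\le\eps/2$ belong to $\Omega\setminus\overline E$. Hence $\tau\ge L'|a|+\eps|c|/2$. As $|x|<L'$ on $C$, it follows that
\[
C\subset\{c\cdot w>\eps|c|/2\}.
\]
Each fiber of $\Omega$ is a centered ball of some radius $s\le\eps$, and its intersection with this half-space lies in a ball of radius $s\sqrt3/2$. Integration over $x$ proves (3).
\end{proof}

\section{A stable annulus in dimension three}\label{sec:annulus}
A short cylinder between two parallel planes is stable \cite{Athanassenas87,Vogel87}, and its horizontal translations give a two-dimensional kernel. We remove this kernel by passing to a piece of an unduloid that extends beyond an inflection circle at one end only.

\begin{proof}[Proof of Theorem~C]
For small $a\ge0$, let $r(z)$ solve
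\[
\frac1{r\sqrt{1+r'^2}}-\frac{r''}{(1+r'^2)^{3/2}}=1,
\qquad r(0)=1-a,\quad r'(0)=0,
\]
on $[z_1,z_2]=[-\pi/12,3\pi/4]$. Then $r=1-a\cos z+O(a^2)$, with all derivatives. Rotating its graph about the $z$-axis gives an embedded annulus $\Sigma_a$ of constant mean curvature, with unit normal
\[
N=(\cos\alpha\cos\vartheta,\ \cos\alpha\sin\vartheta,\ -\sin\alpha),
\qquad\alpha=\arctan r'=a\sin z+O(a^2).
\]
Let $a>0$ be small. The normal takes every horizontal direction on $\{z=0\}$, and its third component changes sign. Therefore $N\cdot e$ changes sign for every $e\ne0$, and $\Sigma_a$ is not a graph.

Let $Q_0(u,u)=\int_{\Sigma_a}(|\nabla u|^2-|A|^2u^2)$. We claim that $Q_0$ is coercive on functions of mean zero. It splits according to the angular frequency $k$. At $a=0$, its Neumann eigenvalues are
\[
k^2+(6j/5)^2-1,\qquad j,k\ge0,
\]
and the case $j=k=0$ corresponds to the constants. By continuity, it suffices to show that the lowest eigenvalue $\Lambda_a$ of frequency one is positive for small $a>0$.

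Let $\varphi(z)\cos\vartheta$ be a corresponding eigenfunction, normalized so that $\varphi\to1$ uniformly as $a\to0$. The first component $N_1$ of the normal satisfies $\Delta N_1+|A|^2N_1=0$. Green's formula gives
\begin{align*}
\Lambda_a\int_{\Sigma_a}N_1\varphi\cos\vartheta
&=\int_{\partial\Sigma_a}\varphi\cos\vartheta\,\partial_\eta N_1\\
&=-\pi a^2\Bigl[\sin z\cos z\Bigr]_{z_1}^{z_2}+o(a^2)
=\frac{\pi a^2}4+o(a^2).
\end{align*}
The integral on the left is positive, so the claim follows. Fix such an $a$.

It remains to construct the body. In a meridian plane, the outer conormals at the two ends are
\[
(\sin\alpha(z_2),\cos\alpha(z_2)),\qquad
(-\sin\alpha(z_1),-\cos\alpha(z_1)).
\]
They are nearly vertical, and both have positive radial component. The lines through the endpoints orthogonal to these vectors, together with their mirror images in the axis, therefore bound a convex quadrilateral. The two profile curves lie in its interior, except for their four endpoints, which lie in the interiors of the four sides. Inscribe in the quadrilateral a smooth curve of positive curvature, symmetric about the axis and tangent to the sides at these four points. It can be chosen so close to the quadrilateral that it encloses the profile curves, and with arbitrarily small curvature at the points of tangency.

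Rotation of this curve gives a smooth strictly convex body in which $\Sigma_a$ has free boundary. The coefficient $q$ in \eqref{eq:quadratic} is the curvature of the inscribed curve at the points of tangency. If it is small enough, the trace inequality shows that $Q$ remains positive definite on functions of mean zero.
\end{proof}

\section{Scope of the results}\label{sec:scope}
\begin{remark}
Theorem~A gives a retraction. It does not determine the homotopy type of $E$, and for general $K$ it does not exclude singular points of $\Sigma$. The connectedness assumption on $K$ cannot be removed, by \cite{SZ99}.
\end{remark}

\begin{remark}
The ambient dimensions in Theorems~A and~B come from compactness arguments and are not explicit. With a log-concave density, however, the same phenomena occur in low dimension. Proposition~\ref{prop:model} gives minimizers with arbitrarily large first Betti number in convex domains of $\R^3$, and Lemma~\ref{lem:closed} gives closed bisecting curves in a disk. The least dimension in which an unweighted convex body has a noncontractible minimizer remains unknown. In particular, we do not claim that the annulus of Theorem~C is isoperimetric. That theorem shows that a proof of Ros's conjecture in $\R^3$ must use more than the second variation.
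\end{remark}

\begin{remark}
We do not assert that the mean curvature in Corollary~\ref{cor:index} vanishes. The corollary shows that the estimates of \cite{CO20,AH21} have no analogue for $b_1(\Sigma)$ with constants independent of the dimension. It does not settle the corresponding question for minimal hypersurfaces, nor the optimality of the factor $1/3$ in \cite{ACS18,BM26}.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AH21} N. S. Aiex and H. Hong, \emph{Index estimates for surfaces with constant mean curvature in $3$-dimensional manifolds}, Calc. Var. Partial Differential Equations \textbf{60} (2021).
\bibitem{ACS18} L. Ambrozio, A. Carlotto, and B. Sharp, \emph{Index estimates for free boundary minimal hypersurfaces}, Math. Ann. \textbf{370} (2018).
\bibitem{Athanassenas87} M. Athanassenas, \emph{A variational problem for constant mean curvature surfaces with free boundary}, J. Reine Angew. Math. \textbf{377} (1987).
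\bibitem{BM26} M. Batista and M. B. Martins, \emph{Morse index, topology, and ends of minimal surfaces with noncompact free boundary}, arXiv:2609.29723.
\bibitem{Caniato26} R. Caniato, \emph{Topology, Morse index, and area of minimal surfaces in three-manifolds}, arXiv:2609.32001.
\bibitem{CMS26} M. P. Cavalcante, A. Mendes, and I. R. dos Santos, \emph{Index estimates for complete noncompact free boundary minimal surfaces}, arXiv:2609.27651.
\bibitem{CO20} M. P. Cavalcante and D. F. de Oliveira, \emph{Index estimates for free boundary constant mean curvature surfaces}, Pacific J. Math. \textbf{305} (2020).
\bibitem{CM23} O. Chodosh and D. Maximo, \emph{On the topology and index of minimal surfaces II}, J. Differential Geom. \textbf{123} (2023).
\bibitem{deDios24} J. de Dios Pont, \emph{Convex sets can have interior hot spots}, preprint, 2024.
\bibitem{DPM15} G. De Philippis and F. Maggi, \emph{Regularity of free boundaries in anisotropic capillarity problems and the validity of Young's law}, Arch. Ration. Mech. Anal. \textbf{216} (2015).
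\bibitem{Fall10} M. M. Fall, \emph{Area-minimizing regions with small volume in Riemannian manifolds with boundary}, Pacific J. Math. \textbf{244} (2010).
\bibitem{Gruter87} M. Gr\"uter, \emph{Boundary regularity for solutions of a partitioning problem}, Arch. Ration. Mech. Anal. \textbf{97} (1987).
\bibitem{GJ86} M. Gr\"uter and J. Jost, \emph{Allard type regularity results for varifolds with free boundaries}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{13} (1986).
\bibitem{Jerison19} D. Jerison, \emph{The two hyperplane conjecture}, Acta Math. Sin. (Engl. Ser.) \textbf{35} (2019).
\bibitem{KZ11} A. V. Kolesnikov and R. I. Zhdanov, \emph{On isoperimetric sets of radially symmetric measures}, Contemp. Math. \textbf{545}, Amer. Math. Soc., 2011.
\bibitem{Maggi12} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.
\bibitem{MRS} D. M\'aximo, P. Reiser, and D. Semola, \emph{Ricci curvature and minimal hypersurfaces with large Betti numbers}, preprint.
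\bibitem{Milman09} E. Milman, \emph{On the role of convexity in isoperimetry, spectral gap and concentration}, Invent. Math. \textbf{177} (2009).
\bibitem{Morgan03} F. Morgan, \emph{Regularity of isoperimetric hypersurfaces in Riemannian manifolds}, Trans. Amer. Math. Soc. \textbf{355} (2003).
\bibitem{Nunes17} I. Nunes, \emph{On stable constant mean curvature surfaces with free boundary}, Math. Z. \textbf{287} (2017).
\bibitem{PR99} R. H. L. Pedrosa and M. Ritor\'e, \emph{Isoperimetric domains in the Riemannian product of a circle with a simply connected space form and applications to free boundary problems}, Indiana Univ. Math. J. \textbf{48} (1999).
\bibitem{RVe15} M. Ritor\'e and E. Vernadakis, \emph{Isoperimetric inequalities in Euclidean convex bodies}, Trans. Amer. Math. Soc. \textbf{367} (2015).
\bibitem{Ros05} A. Ros, \emph{The isoperimetric problem}, in Global theory of minimal surfaces, Clay Math. Proc. \textbf{2}, Amer. Math. Soc., 2005.
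\bibitem{Ros06} A. Ros, \emph{One-sided complete stable minimal surfaces}, J. Differential Geom. \textbf{74} (2006).
\bibitem{RV95} A. Ros and E. Vergasta, \emph{Stability for hypersurfaces of constant mean curvature with free boundary}, Geom. Dedicata \textbf{56} (1995).
\bibitem{Sargent17} P. Sargent, \emph{Index bounds for free boundary minimal surfaces of convex bodies}, Proc. Amer. Math. Soc. \textbf{145} (2017).
\bibitem{SZ99} P. Sternberg and K. Zumbrun, \emph{On the connectivity of boundaries of sets minimizing perimeter subject to a volume constraint}, Comm. Anal. Geom. \textbf{7} (1999).
\bibitem{Vogel87} T. I. Vogel, \emph{Stability of a liquid drop trapped between two parallel planes}, SIAM J. Appl. Math. \textbf{47} (1987).
\bibitem{WX19} G. Wang and C. Xia, \emph{Uniqueness of stable capillary hypersurfaces in a ball}, Math. Ann. \textbf{374} (2019).
\end{thebibliography}
\end{document}
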